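\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{nota*}{Notation}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Fourier restriction and explicit Salem measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge1$ and $0<\alpha<d$, we give a deterministic Salem measure of dimension $\alpha$ on $\RR^d$ whose $L^2$ Fourier extension estimate holds for all $p>2d/\alpha$. This exponent cannot be lowered. For general $\alpha$ it was reached by {\L}aba and Wang using Bourgain's random $\Lambda(p)$ sets and random translations; we replace both by formulas. It follows that every admissible combination of Frostman exponent, Fourier decay exponent and restriction exponent belongs to a deterministic measure. Our translations work for arbitrary digit sets, so they also give deterministic Ahlfors regular Salem measures and deterministic Salem sets without three-term progressions.
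\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}

Consider the following properties of a compactly supported Borel probability measure $\mu$ on $\RR^d$:
\begin{itemize}
\item[(A)] $\mu(B(x,r))\lesssim r^a$ for $x\in\RR^d$ and $r>0$;
\item[(B)] $|\widehat\mu(\xi)|\lesssim(1+|\xi|)^{-b/2}$ for $\xi\in\RR^d$;
\item[(R)] $\|\widehat{f\mu}\|_{L^p(\RR^d)}\lesssim\|f\|_{L^2(\mu)}$ for $f\in L^2(\mu)$.
\end{itemize}
Let $a(\mu)$ and $b(\mu)$ be the suprema of the exponents for which (A) and (B) hold, and let $p(\mu)$ be the infimum of the exponents for which (R) holds.

\begin{thm}[Mockenhaupt \cite{Mo}, Mitsis \cite{Mi}, Bak--Seeger \cite{BS}]\label{MMBS}
If $0<a,b<d$, then \textup{(A)} and \textup{(B)} imply \textup{(R)} for $p\ge p_*(a,b,d):=(4d-4a+2b)/b$.
\end{thm}

Conversely, if $f$ is the indicator function of $B(x,r)$, then $|\widehat{f\mu}(\xi)|\gtrsim\mu(B(x,r))$ for $|\xi|\le 1/(10r)$. Hence (R) implies (A) with $a=2d/p$. A measure with $a(\mu)=a$ and $b(\mu)=b$ in $(0,d)$ therefore satisfies
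\begin{equation}\label{window}
\frac{2d}{a}\le p(\mu)\le p_*(a,b,d).
\end{equation}
This interval is nonempty exactly when $b\le2a$. We call $\mu$ a \emph{Salem measure of dimension $\alpha$} if its support has Hausdorff dimension $\alpha$ and (B) holds for every $b<\alpha$. Such a measure has $a(\mu)\le\alpha$, and so $p(\mu)\ge2d/\alpha$.

\begin{problem}\label{prob}
Is there a deterministic Salem measure of dimension $\alpha$ with $p(\mu)=2d/\alpha$? More generally, which values in \eqref{window} are attained by deterministic measures?
\end{problem}

As usual in this subject, a deterministic measure is one given by a formula, up to the choice of growth rates for auxiliary sequences. An exhaustive search through the outcomes of a random construction does not qualify.

\begin{nota*}
We put $e(u)=e^{-2\pi iu}$ and $\widehat\mu(\xi)=\int e(x\cdot\xi)\,d\mu(x)$. We write $[N]=\{0,\dots,N-1\}$, and $\{y\}\in[0,1)$ is the fractional part of $y$. The symbols $\lesssim$, $\gtrsim$ and $\sim$ hide constants that may depend on $d$, on the exponents and on the measure in question.
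\end{nota*}

\subsection{Motivation}

The upper end of \eqref{window} is well understood. Hambrook and {\L}aba \cite{HL} and Chen \cite{Ch} proved that it is sharp for $d=1$ and $b\le a$ by placing progressions inside random Cantor sets. Answering a question of Seeger, Fraser, Hambrook and Ryou \cite{FHR} found deterministic examples for $d=1$ and all $b\le2a$; see also Li and Liu \cite{LL}. They later treated all dimensions \cite{FHR2}.

The lower end calls for a measure with as little additive structure as its dimension allows. Shmerkin and Suomala \cite{SS} and Chen and Seeger \cite{CS} reached it for dimensions of the form $\alpha=d/k$, with $k$ an integer, by studying convolution powers of random measures. {\L}aba and Wang \cite{LW} obtained the range $p>2d/\alpha$ for every $\alpha$, with the Salem property when $\alpha\le2$. Randomness enters their proof twice. The digit sets of their Cantor set come from Bourgain's $\Lambda(p)$ theorem \cite{Bo}, and the Fourier decay comes from translating these sets at random, as in \cite{LP}.

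The classical deterministic Salem sets are Kaufman's sets \cite{Ka}
\[
E(\tau)=\{x\in\RR:\ \dist(qx,\ZZ)\le q^{-1-\tau}\text{ for infinitely many integers }q\ge1\},\qquad\tau>0,
\]
of dimension $\alpha=2/(2+\tau)$. They have analogues in $\RR^d$ \cite{FH}. Theorem \ref{MMBS} is shown in \cite{FHR} to be sharp for a particular measure on $E(\tau)$. In fact no measure on $E(\tau)$ does better.

\begin{prop}\label{Etau}
If $\mu(E(\tau))>0$, then $p(\mu)\ge2+2\tau=p_*(\alpha,\alpha,1)$.
\end{prop}

Thus Problem \ref{prob} requires different sets. New deterministic Salem sets have recently been constructed in \cite{LSX} and \cite{FWZ}. J.~Li \cite{Li} used the finite-field digit sets of \cite{LSX} to realize every restriction exponent on the line, by measures with $a(\mu)=1$ and $b(\mu)=0$. To our knowledge, no deterministic Salem measure with $p(\mu)=2d/\alpha$ was known for any $\alpha$ such that $d/\alpha$ is not an integer.

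\subsection{Main Result}\label{mainsec}

The next two theorems solve Problem \ref{prob}.

\begin{thm}\label{main}
Let $d\ge1$ and $0<\alpha<d$. There is a deterministic Borel probability measure $\mu$ on $[0,4]^d$ with the following properties.
\begin{itemize}
\item Its support has Hausdorff dimension and box dimension $\alpha$.
\item For every $\epsilon>0$, we have $r^{\alpha+\epsilon}\lesssim_\epsilon\mu(B(x,r))\lesssim_\epsilon r^{\alpha-\epsilon}$ for $x\in\supp\mu$ and $0<r<1$.
\item It satisfies \textup{(B)} for every $b<\alpha$.
\item It satisfies \textup{(R)} for every $p>2d/\alpha$.
\end{itemize}
\end{thm}

\begin{thm}\label{main2}
Let $0<a,b<d$ and $2d/a\le p_0\le p_*(a,b,d)$. There is a deterministic measure $\mu$ on $\RR^d$ with
\[
a(\mu)=a,\qquad b(\mu)=b,\qquad p(\mu)=p_0,
\]
whose support has Hausdorff dimension $\max(a,b)$.
\end{thm}

So \eqref{window} is the only relation among the three exponents. The case $p_0=p_*(a,b,d)$ recovers the optimality of Theorem \ref{MMBS} proved in \cite{FHR,FHR2}.

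The Salem property in Theorem \ref{main} is an instance of a general result. Put
\[
N_j=2^{j^2},\qquad R_0=1,\qquad R_j=N_1\cdots N_j.
\]
Let $D_j\subseteq[N_j]^d$ be any nonempty \emph{digit sets}. Put $T_j=|D_j|$, and list $D_j$ in lexicographic order as $v_j(0),\dots,v_j(T_j-1)$. Let $q_0=1$, and let $q_j$ be the least prime larger than $\max(q_{j-1},T_j,T_{j+1})$. For $t\in\Omega:=\prod_{j\ge1}[T_j]$, define $\sigma_i(t)\in[0,1)^d$ and $X(t)\in\RR^d$ by
\begin{align}
\sigma_{i,\ell}(t)&=\Bigg\{\sum_{j=1}^{i-2}\frac{(t_{j+1}-t_j)^{di+\ell}}{q_j}\Bigg\}\qquad(1\le\ell\le d),\label{sigma}\\
X(t)&=\sum_{i\ge1}\frac1{R_{i-1}}\Big(\frac{v_i(t_i)}{N_i}+\sigma_i(t)\Big).\label{X}
\end{align}
Let $\mu$ be the image under $X$ of the uniform product measure on $\Omega$. Since $\sigma_i$ depends only on $t_1,\dots,t_{i-1}$, this is a Cantor construction in which the children of each node form a translate of $D_i/R_i$.

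\begin{thm}\label{salem}
If $T_j=N_j^{\alpha+o(1)}$ with $0<\alpha\le d$, then $\mu$ is a Salem measure of dimension $\alpha$.
\end{thm}

Only the cardinalities of the digit sets appear in the hypothesis. Their other properties are at our disposal.

\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}
\item For $0<\alpha<d$, there is a deterministic Salem measure on $\RR^d$ such that $\mu(B(x,r))\sim r^\alpha$ for $x\in\supp\mu$ and $0<r<1$.
\item For $0<\alpha\le1$, there is a deterministic Salem measure of dimension $\alpha$ on $\RR$ whose support contains no three-term arithmetic progression.
\end{enumerate}
\end{cor}

Random examples of the second kind are due to Shmerkin \cite{Sh}.

\begin{remark}
We make no claim at $p=2d/\alpha$ or at $b=\alpha$. The only choice in the measure of Theorem \ref{main} is an integer sequence $m_j$ that tends to infinity slowly enough. How slowly depends on constants in a decoupling inequality, which we do not estimate.
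\end{remark}

\subsection{Idea of the Proof of Theorem \ref{main}}

For the digits we need sets of about $N^{2/p}$ integers in $[N]$ whose $\Lambda(p)$ constant is $N^{o(1)}$. When $p/2$ is an integer, such sets can be found by counting solutions of equations. For other $p$ we use the integer points on the graph of the quadratic map
\begin{equation}\label{Q}
\bQ(g_1,\dots,g_m)=\Big(\sum_{\nu=1}^m\big(g_\nu^{(i)}\big)^2\Big)_{0\le i<s},
\end{equation}
where the $g_\nu$ are real polynomials and $g^{(i)}$ is the $i$th derivative. The critical exponent is close to $2+8s/m$, and these numbers are dense in $(2,\infty)$. The decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ} reduces the $\Lambda(p)$ bound to an inequality between dimensions. We prove that inequality by degenerating a subspace, as in the Borel fixed point theorem.

The Fourier decay cannot come from the digits, since quadratic Weyl sums are large on major arcs. It comes from \eqref{sigma}. After a Fourier expansion, the translations join each $t_j$ to $t_{j+1}$ by a matrix whose norm is controlled by Weil's bound. The digits contribute only diagonal unitary factors, and so drop out of the estimate. Products of matrices play a similar role for the Rudin--Shapiro polynomials \cite{Ru}.

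To combine the two ingredients we follow the scheme of \cite{LW}: the digits give a local extension estimate, and the decay makes it global.

\subsection{Structure of Remainder of Paper}

Section \ref{secchain} contains the exponential sum estimate. Section \ref{secmu} proves Theorem \ref{salem} and Corollary \ref{cor}. Section \ref{secdigits} constructs the digit sets, and Section \ref{secext} completes the proof of Theorem \ref{main}. Theorem \ref{main2} and Proposition \ref{Etau} are proved in Section \ref{secfail}.

\section{Chain Lemma}\label{secchain}

We use Weil's bound \cite[Theorem 5.38]{LN}: if $q$ is prime and $P\in\mathbb F_q[x]$ has degree $n$ with $1\le n<q$, then $|\sum_{x\in[q]}e(P(x)/q)|\le(n-1)\sqrt q$. The point of the following lemma is that the functions $u_j$ are arbitrary.

\begin{lem}[Chain Lemma]\label{chain}
Let $r,J\ge2$. For $1\le j\le r$, let $u_j$ be a function on $[T_j]$ with $|u_j|\le1$. For $1\le j<r$, let $q_j\ge\max(T_j,T_{j+1})$ be prime, and let $P_j\in x^2\ZZ[x]$ have degree at most $J$. Let $\Delta$ be the product of those $q_j$ that divide every coefficient of $P_j$. Then
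\[
\Bigg|\sum_{t_1,\dots,t_r}\ \prod_{j=1}^ru_j(t_j)\prod_{j=1}^{r-1}e\Big(\frac{P_j(t_{j+1}-t_j)}{q_j}\Big)\Bigg|
\le J^r\big(\Delta\,T_1T_r\,q_1\cdots q_{r-1}\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $A_j$ be the $T_j\times T_{j+1}$ matrix with entries $e(P_j(y-x)/q_j)$, and let $U_j$ be the diagonal matrix with entries $u_j$. The sum equals
\[
u_1^{\mathsf T}A_1U_2A_2\cdots U_{r-1}A_{r-1}u_r,
\]
so its modulus is at most $(T_1T_r)^{1/2}\prod_j\|A_j\|$.

Now $A_j$ is a submatrix of a $q_j\times q_j$ circulant matrix whose eigenvalues are
\[
\sum_{x\in[q_j]}e\big((P_j(x)+zx)/q_j\big),\qquad z\in[q_j].
\]
Thus $\|A_j\|\le q_j$ in all cases. If some coefficient of $P_j$ is not divisible by $q_j$, then $P_j(x)+zx$ has degree between $2$ and $J$ modulo $q_j$. In that case $\|A_j\|\le J\sqrt{q_j}$, by Weil's bound if $q_j>J$ and trivially otherwise.
\end{proof}

The next lemma removes the fractional parts in \eqref{sigma} at a logarithmic cost.

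\begin{lem}\label{expand}
Let $\Pi\ge1$ be an integer and let $\theta\in\RR$. There are numbers $c_\Pi(\theta,h)$, for $h\in\ZZ/\Pi\ZZ$, such that
\begin{equation}\label{exp1}
e(\theta\{y\})=\sum_hc_\Pi(\theta,h)e(hy)\quad\text{for }y\in\Pi^{-1}\ZZ,\qquad\sum_h|c_\Pi(\theta,h)|\lesssim\log(2\Pi).
\end{equation}
If $\Delta$ divides $\Pi$ and $\Delta>2|\theta|>0$, then
\begin{equation}\label{exp2}
\sum_{h\,:\,\Delta\mid h}|c_\Pi(\theta,h)|\lesssim\frac{\log(2\Pi)}{|\theta|}.
\end{equation}
\end{lem}

\begin{proof}
Fourier inversion gives the expansion with $c_\Pi(\theta,h)=\Pi^{-1}\sum_{u\in[\Pi]}e((\theta-h)u/\Pi)$. Summing the geometric series,
\[
|c_\Pi(\theta,h)|\le\min\big(1,\dist(\theta-h,\Pi\ZZ)^{-1}\big).
\]
This proves \eqref{exp1}. For \eqref{exp2}, take representatives with $|h|\le\Pi/2$. The distance above is $|\theta|$ when $h=0$, and it is at least $|h|/2$ when $h$ is a nonzero multiple of $\Delta$.
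\end{proof}

\section{Properties of the measure \texorpdfstring{$\mu$}{mu}}\label{secmu}

In this section the digit sets are arbitrary, subject to $T_j=N_j^{\alpha+o(1)}$.

\subsection{Preliminaries}

Bertrand's postulate gives $T_j<q_j\le2^j\max_{i\le j+1}T_i$, so $q_j=N_j^{\alpha+o(1)}$. Since $\log_2R_n=(1/3+o(1))n^3$, we have
\begin{equation}\label{sizes}
R_{n+1}=R_n^{1+o(1)},\qquad T_1\cdots T_n=R_n^{\alpha+o(1)},\qquad q_1\cdots q_n=R_n^{\alpha+o(1)},
\end{equation}
and any factor of size $n^{O(n)}$ is $R_n^{o(1)}$. Put $\Pi_i=q_1\cdots q_{i-2}$, with $\Pi_1=\Pi_2=1$. The sum in \eqref{sigma} lies in $\Pi_i^{-1}\ZZ$.

\subsection{Support of \texorpdfstring{$\mu$}{mu}}

Let $X_n$ be the sum of the first $n$ terms in \eqref{X}. It depends only on $t_1,\dots,t_n$, and
\begin{equation}\label{tail}
X(t)-X_n(t)\in[0,4/R_n]^d\qquad(n\ge0).
\end{equation}
Thus $\supp\mu=X(\Omega)$ is covered by $T_1\cdots T_n$ cubes of side $4/R_n$, each of measure at least $(T_1\cdots T_n)^{-1}$. By \eqref{sizes}, the support has upper box dimension at most $\alpha$, and
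\begin{equation}\label{lower}
\mu(B(x,r))\gtrsim_\epsilon r^{\alpha+\epsilon}\qquad(x\in\supp\mu,\ 0<r<1).
\end{equation}
Condition (B) with $b\le d$ forces the support to have Hausdorff dimension at least $b$ \cite[Section 3.6]{Ma}. Hence Theorem \ref{salem} follows from the next proposition.

\subsection{Fourier decay of \texorpdfstring{$\mu$}{mu}}

\begin{prop}\label{decay}
We have $|\widehat\mu(\xi)|\le|\xi|^{-\alpha/2+o(1)}$ as $|\xi|\to\infty$.
\end{prop}

\begin{proof}
Let $\xi_{\ell_0}$ be a coordinate of $\xi$ of largest modulus, and define $n$ by $R_{n-1}\le|\xi_{\ell_0}|<R_n$. Put
\[
n'=(d+1)n,\qquad r=n-\lceil n^{2/3}\rceil,\qquad\theta_{i,\ell}=\xi_\ell/R_{i-1}.
\]
Then $R_n/R_r\le2^{n^2(n-r)}=R_n^{o(1)}$. Also $R_{n'}\ge R_n^{d+1}$, so by \eqref{tail} we may replace $X$ by $X_{n'}$ in $\widehat\mu(\xi)$ with an error $O(R_n^{-d})$.

Apply Lemma \ref{expand} to each factor $e(\theta_{i,\ell}\sigma_{i,\ell}(t))$ with $i\le n'$. We obtain
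\begin{equation}\label{muhat}
\widehat\mu(\xi)=\sum_{\bh}c(\bh)\,\Sigma(\bh)+O(R_n^{-d}),\qquad c(\bh)=\prod_{i,\ell}c_{\Pi_i}(\theta_{i,\ell},h_{i,\ell}),
\end{equation}
where $\bh=(h_{i,\ell})$ with $h_{i,\ell}\in[\Pi_i]$, and $\Sigma(\bh)$ is the average over $t_1,\dots,t_{n'}$ of
\[
\prod_{j=1}^{n'}e\Big(\frac{\xi\cdot v_j(t_j)}{R_j}\Big)\prod_{j=1}^{n'-2}e\Big(\frac{P_j(t_{j+1}-t_j)}{q_j}\Big),\qquad
P_j(x)=\sum_{i=j+2}^{n'}\sum_{\ell=1}^dh_{i,\ell}\,x^{di+\ell}.
\]
Since $\log\Pi_i=O(n^3)$, \eqref{exp1} gives $\sum_\bh|c(\bh)|\le n^{O(n)}$.

Define
\[
\Delta(\bh)=\gcd(\Pi_{r+1},h_{r+1,\ell_0},\dots,h_{n,\ell_0}).
\]
The exponents $di+\ell$ are distinct. So if $j<r$ and $q_j$ divides every coefficient of $P_j$, then $q_j$ divides $\Delta(\bh)$. The primes $q_j$ are distinct as well. Fix $t_{r+1},\dots,t_{n'}$ and apply Lemma \ref{chain} to the remaining sum, with $J=d(n'+1)$. The factor containing $P_r$ is absorbed into $u_r$. By \eqref{sizes},
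\[
|\Sigma(\bh)|\le\frac{J^r(\Delta(\bh)\,T_1T_r\,q_1\cdots q_{r-1})^{1/2}}{T_1\cdots T_r}=\Delta(\bh)^{1/2}R_n^{-\alpha/2+o(1)}.
\]
Hence the terms of \eqref{muhat} with $\Delta(\bh)\le2R_n/R_r$ contribute at most $R_n^{-\alpha/2+o(1)}$.

For the other terms we use $|\Sigma(\bh)|\le1$. There are at most $2^n$ possible values $\Delta$ of $\Delta(\bh)$. Fix one with $\Delta>2R_n/R_r$. For $r<i\le n$, the number $\Delta$ divides both $\Pi_i$ and $h_{i,\ell_0}$, and
\[
2^{r^2(n-i)}\le|\theta_{i,\ell_0}|\le R_n/R_r<\Delta/2.
\]
Use \eqref{exp2} for these indices and \eqref{exp1} for all others. The total contribution is at most
\[
n^{O(n)}\prod_{i=r+1}^n2^{-r^2(n-i)}=2^{-(1/2+o(1))n^{10/3}},
\]
which decays faster than any power of $R_n$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

(1) Divide the positive integers into blocks, the $j$th block being $\{i:R_{j-1}<2^i\le R_j\}$. Proceeding in increasing order, call $i$ \emph{free} if it is not among the last three elements of its block and fewer than $\alpha i/d$ smaller integers are free. The blocks grow in length and $\alpha<d$, so the number $F(i)$ of free integers up to $i$ is $\alpha i/d+O(1)$. Let $D_j$ consist of the vectors $R_j\sum_i\epsilon_i2^{-i}$, where $i$ runs over the free integers of the $j$th block and $\epsilon_i\in\{0,1\}^d$. Then $T_j\sim N_j^\alpha$, so $\mu$ is a Salem measure.

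Suppose that $R_{n-1}\le2^i<R_n$. Partition $\Omega$ according to the vectors $\epsilon_{i'}$ with $i'\le i$. There are $2^{dF(i)}\sim2^{\alpha i}$ classes. They have equal measure, and their images have diameter $O(2^{-i})$. Since $D_j\subseteq8\ZZ^d$, \eqref{tail} shows that different values of $(t_1,\dots,t_{n-1})$ give images at least $4/R_{n-1}$ apart. Classes sharing this value have images within $O(2^{-i})$ of distinct points of a translate of $2^{-i}\ZZ^d$. So a ball of radius $2^{-i}$ meets $O(1)$ images, and $\mu(B(x,r))\sim r^\alpha$ on the support.

(2) Salem and Spencer \cite{SaSp} gave explicit subsets of $[N]$ of size $N^{1-o(1)}$ with no three-term progression. Initial segments of these sets, multiplied by $16$, give progression-free sets $D_j\subseteq16\ZZ\cap[N_j]$ with $T_j=N_j^{\alpha+o(1)}$. Suppose that $X(t)+X(t'')=2X(t')$ and that the three sequences agree before position $j$. They then have the same $\sigma_1,\dots,\sigma_j$, and \eqref{tail} gives
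\[
|v_j(t_j)+v_j(t''_j)-2v_j(t'_j)|\le8.
\]
The left side is a multiple of $16$, so it vanishes, and $t_j=t_j'=t_j''$. By induction, $t=t'=t''$. \qed

\section{Construction of the digit sets}\label{secdigits}

For a finite set $S\subseteq\ZZ^w$ and $p\ge2$, let $K_p(S)$ be the best constant in
\[
\Big\|\sum_{y\in S}c_y\,e(y\cdot x)\Big\|_{L^p([0,1]^w)}\le K_p(S)\|c\|_2.
\]
Minkowski's inequality gives $K_p(S\times S')\le K_p(S)K_p(S')$.

\subsection{Decoupling for quadratic maps}

Let $\bQ:\RR^\kappa\to\RR^n$ be a tuple of quadratic forms and let $2\le p<\infty$. By \cite[Theorem 1.1]{GOZZ}, the $\ell^2L^p$ decoupling constant of the graph of $\bQ$ over $[0,1]^\kappa$, for cubes of dyadic side $1/M$, is $O_\epsilon(M^{\Gamma+\epsilon})$, where
\begin{equation}\label{Gamma}
\Gamma=\max_{0\le\kappa'\le\kappa,\ 0\le n'\le n}\Big((\kappa'-\mathfrak d_{\kappa',n'})\Big(\frac12-\frac1p\Big)-\frac{2(n-n')}p\Big).
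\end{equation}
Here $\mathfrak d_{\kappa',n'}$ is the least number of variables on which $\Lambda\circ\bQ|_H$ depends. The minimum is over subspaces $H$ of dimension $\kappa'$, linear coordinates on $H$, and linear maps $\Lambda$ of rank $n'$ on $\RR^n$.

For a subspace $V\subseteq\RR^\kappa$, put $\rho(V)=\dim\spn\bQ(V)$.

\begin{lem}\label{dec}
Suppose that $\bQ$ has integer coefficients and that $(\frac12-\frac1p)\dim V-\frac2p\rho(V)\le\Gamma_0$ for every subspace $V$. Then
\[
K_p\big(\{(y,\bQ(y)):y\in[M]^\kappa\}\big)\lesssim_{\bQ,p}M^{\Gamma_0+1}.
\]
\end{lem}

\begin{proof}
Choose $H$, $\Lambda$ and coordinates that attain $\mathfrak d_{\kappa',n'}$. Let $V\subseteq H$ be the subspace on which the variables occurring in $\Lambda\circ\bQ|_H$ vanish. Then $\dim V=\kappa'-\mathfrak d_{\kappa',n'}$ and $\bQ(V)\subseteq\ker\Lambda$, so $\rho(V)\le n-n'$. By \eqref{Gamma}, $\Gamma\le\Gamma_0$.

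The passage to exponential sums is the standard one from \cite{BD}. We may assume that $M$ is dyadic. Apply the decoupling inequality to the functions
\[
c_y\,e\big((y/M,\bQ(y)/M^2)\cdot x\big)\,\psi(x/R),
\]
where $\psi\ne0$ is a Schwartz function with $\widehat\psi$ compactly supported. Then let $R\to\infty$ and use periodicity.
\end{proof}

\subsection{Sums of squares of derivatives}

Let $\mathcal P_k$ be the space of real polynomials of degree less than $k$. From now on $\bQ:\mathcal P_k^m\to\mathcal P_{2k}^s$ is the map \eqref{Q}. We identify polynomials with their vectors of coefficients.

\begin{lem}\label{algebra}
Every subspace $V\subseteq\mathcal P_k^m$ satisfies $\rho(V)\ge\frac{2s}m\dim V-2s^2$.
\end{lem}

\begin{proof}
Assume that $V\ne0$ and put $E=\lceil\dim V/m\rceil$. The number $\rho(V)$ is the rank of the linear map induced by $\bQ$ on the symmetric square of $V$. It therefore cannot increase when we pass to a limit in a Grassmannian. It is unchanged by the substitutions $x\mapsto x+h$ and $x\mapsto\lambda x$, $\lambda\ne0$, since these act on the values of $\bQ$ by invertible linear maps.

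Let $V_h=\{\bg(\cdot+h):\bg\in V\}$. Its Pl\"ucker coordinates are polynomials in $h$, so $V'=\lim_{h\to\infty}V_h$ exists. This limit is translation invariant, and hence closed under differentiation. Since $\dim V'>m(E-1)$, it contains a vector-valued polynomial of degree at least $E-1$. It thus contains one, say $\bg$, of degree exactly $E-1$. Let $u\in\RR^m\setminus\{0\}$ be the leading coefficient of $\bg$.

As $\lambda\to\infty$, the polynomial $\lambda^{-(E-1-i)}\bg^{(i)}(\lambda x)$ tends to a nonzero multiple of $ux^{E-1-i}$. So the dilates of $\spn(\bg,\bg',\dots,\bg^{(E-1)})\subseteq V'$ tend to $u\mathcal P_E$. It follows that
\[
\rho(V)\ge\rho(V')\ge\rho(u\mathcal P_E).
\]

We have $\bQ(ug)=|u|^2((g^{(i)})^2)_{i<s}$, and $|u|^2\ne0$. The products $g(x)g(y)$ with $g\in\mathcal P_E$ span the space $\mathcal S_E$ of symmetric polynomials of degree less than $E$ in each variable. Hence $\rho(u\mathcal P_E)$ is the rank on $\mathcal S_E$ of the map
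\[
F\longmapsto\big((\partial_x^i\partial_y^iF)(x,x)\big)_{0\le i<s}.
\]
A nonzero symmetric polynomial has the form $F=(x-y)^{2i}G$ with $G(x,x)\not\equiv0$, and then $(\partial_x^i\partial_y^iF)(x,x)=(-1)^i(2i)!\,G(x,x)$. So the kernel is contained in $(x-y)^{2s}\mathcal S_{E-2s}$. If $E>2s$, the rank is at least
\[
\binom{E+1}2-\binom{E-2s+1}2=2sE-2s^2+s.
\]
If $E\le2s$, the kernel is zero and the rank is at least $E^2/2\ge2sE-2s^2$.
\end{proof}

When $p=2+8s/m$ we have $\frac12-\frac1p=\frac2p\cdot\frac{2s}m$. Lemmas \ref{dec} and \ref{algebra} therefore give
\begin{equation}\label{graph}
K_{2+8s/m}\big(\{(\bg,\bQ(\bg)):\bg\in[M]^{mk}\}\big)\lesssim_{m,s,k}M^{2s^2+1}.
\end{equation}
The exponent on the right does not depend on $k$.

\subsection{Passing to the integers}

\begin{lem}\label{encode}
Let $S\subseteq[B]^w$.
\begin{enumerate}
\item If a homomorphism $\pi:\ZZ^w\to\ZZ^{w'}$ is injective on $S$, then $K_p(S)\le K_p(\pi S)$.
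\item If $G=10wB$ and $\pi(y)=\sum_{i=1}^wy_iG^{i-1}$, then $K_p(\pi S)\le2K_p(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(x)=\sum_{y\in S}c_ye(y\cdot x)$ with $\|c\|_2=1$. For (1), the function $z\mapsto F(x+\pi^{\mathsf T}z)$ has frequencies in $\pi S$ and coefficients of moduli $|c_y|$. Bound its $L^p$ norm, and then integrate in $x$.

For (2), let $x$ be uniform in $[0,1)$, with base $G$ digits $x_1,x_2,\dots$. We must estimate the $L^p$ norm of $F(Z)$, where $Z_i=\{G^{i-1}x\}$. Put $Y_i=(x_i+U_i)/G$, with further independent variables $U_i$ uniform in $[0,1)$. Then $Y$ is uniform in $[0,1)^w$ and $|Z_i-Y_i|\le1/G$. Taylor expansion about $Y$ gives
\[
\|F(Z)\|_p\le\sum_\beta\frac{\|\partial^\beta F\|_p}{\beta!\,G^{|\beta|}}\le K_p(S)\exp(2\pi wB/G)\le2K_p(S).\qedhere
\]
\end{proof}

\subsection{The sets \texorpdfstring{$D_j$}{Dj}}

Let $p=2d/\alpha>2$. For an integer $m\ge1$, put
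\[
s=\lceil(p-2)m/8\rceil,\qquad k=m^2,\qquad w=(m+4s)k,\qquad L=mk^s.
\]
Given $N\ge(10wL)^w$, let $M$ be the largest integer with $(10wLM)^w\le N$. If $\bg\in[M]^{mk}$, each of the $2sk$ coefficients of $\bQ(\bg)$ lies in $[(LM)^2]$, and so has two digits in base $LM$. List the $mk$ coefficients of $\bg$, followed by these $4sk$ digits. Read the list as an integer in base $10wLM$. Let $S(m,N)\subseteq[N]$ be the set of the $M^{mk}$ integers obtained in this way. For smaller $N$, put $S(m,N)=\{0\}$.

The set of lists maps bijectively onto the set in \eqref{graph} by a homomorphism, and $p\le2+8s/m$. The two parts of Lemma \ref{encode} thus give $K_p(S(m,N))\lesssim_mM^{2s^2+1}$. Therefore
\[
\lim_{N\to\infty}\frac{\log|S(m,N)|}{\log N}=\frac m{m+4s},\qquad
\limsup_{N\to\infty}\frac{\log K_p(S(m,N))}{\log N}\le\frac{2s^2+1}w.
\]
These quantities are $2/p+O(1/m)$ and $O(1/m)$, respectively. Consequently, if $m_j\to\infty$ slowly enough, the sets $D_j=S(m_j,N_j)^d$ satisfy
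\begin{equation}\label{digits}
T_j=N_j^{\alpha+o(1)},\qquad K_{2d/\alpha}(D_j)=N_j^{o(1)}.
\end{equation}
The measure of Theorem \ref{main} is the measure of Subsection \ref{mainsec} with these digit sets.

\section{Proof of the extension estimate}\label{secext}

\subsection{The local estimate}

The following lemma lets us replace points by small clusters.

\begin{lem}\label{cluster}
Let $p\ge2$. Let $(x_\omega)$ be a finite family in $\RR^d$ such that
\begin{equation}\label{mean}
\Big(R^{-d}\int_{[0,R]^d}\Big|\sum_\omega c_\omega e(x_\omega\cdot\eta)\Big|^pd\eta\Big)^{1/p}\le K\|c\|_2\qquad\text{for all }c.
\end{equation}
Let $\nu_\omega$ be complex measures on $[0,4/R]^d$, and put $F(\xi)=\sum_\omega e(x_\omega\cdot\xi)\widehat\nu_\omega(\xi)$. For a multi-index $\beta$, put $d\nu_{\omega,\beta}(y)=(Ry/4)^\beta d\nu_\omega(y)$. Then, for every $z\in\RR^d$,
\[
\Big(R^{-d}\int_{[0,R]^d}|F(z+\eta)|^pd\eta\Big)^{1/p}\le K\sum_\beta\frac{(8\pi)^{|\beta|}}{\beta!}\Big(\sum_\omega|\widehat\nu_{\omega,\beta}(z)|^2\Big)^{1/2}.
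\]
\end{lem}

\begin{proof}
We have $\widehat\nu_\omega(z+\eta)=\sum_\beta\frac{(-8\pi i)^{|\beta|}}{\beta!}(\eta/R)^\beta\,\widehat\nu_{\omega,\beta}(z)$. Apply \eqref{mean} for each $\beta$.
\end{proof}

In each application we use that $|(Ry/4)^\beta|\le1$ and that $\sum_\beta(8\pi)^{|\beta|}/\beta!=e^{8\pi d}$.

\begin{prop}\label{local}
Assume \eqref{digits}, and let $p=2d/\alpha$. For every cube $I$ of side $R\ge1$,
\[
\|\widehat{f\mu}\|_{L^p(I)}\lesssim_\epsilon R^\epsilon\|f\|_{L^2(\mu)}.
\]
\end{prop}

\begin{proof}
Let $K^{(n)}$ be the best constant in \eqref{mean} for $R=R_n$ and the family $X_n(t_1,\dots,t_n)$. Then $K^{(0)}=1$. We claim that
\begin{equation}\label{step}
K^{(n)}\le2^de^{8\pi d}K_p(D_n)K^{(n-1)}.
\end{equation}
Write $\omega=(t_1,\dots,t_{n-1})$. Given coefficients $c_{\omega,t_n}$, let $\nu_\omega$ have mass $c_{\omega,t_n}$ at $\sigma_n(\omega)/R_{n-1}+v_n(t_n)/R_n$. Apply Lemma \ref{cluster} with $x_\omega=X_{n-1}(\omega)$ and $R=R_{n-1}$, and take the $L^p$ mean over $z\in[-R_n,R_n]^d$.

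For each fixed $\eta$, the points $z+\eta$ cover $[0,R_n]^d$. So the left side is at least $2^{-d}$ times the $L^p$ mean of $F$ over that cube. On the right, $|\widehat\nu_{\omega,\beta}(z)|$ is the modulus of a trigonometric polynomial in $z/R_n$ with frequencies in $D_n$. Its $L^p$ mean is at most $K_p(D_n)(\sum_{t_n}|c_{\omega,t_n}|^2)^{1/2}$. Minkowski's inequality now gives \eqref{step}.

Next let $\omega=(t_1,\dots,t_n)$, and let $\Omega_\omega\subseteq\Omega$ be the corresponding cylinder. Let $\nu_\omega$ be the image under $X-X_n$ of the measure $f(X(t))\,dt$ on $\Omega_\omega$. By Cauchy--Schwarz,
\[
\sum_\omega|\widehat\nu_{\omega,\beta}(z)|^2\le(T_1\cdots T_n)^{-1}\|f\|_{L^2(\mu)}^2.
\]
By \eqref{tail}, Lemma \ref{cluster} applies with $x_\omega=X_n(\omega)$, $R=R_n$ and $F=\widehat{f\mu}$. Together with \eqref{step}, it shows that
\[
\|\widehat{f\mu}\|_{L^p(z+[0,R_n]^d)}\le C^{n+1}R_n^{d/p}\prod_{j\le n}\frac{K_p(D_j)}{T_j^{1/2}}\ \|f\|_{L^2(\mu)},
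\]
where $C$ depends only on $d$. Since $d/p=\alpha/2$, the constant is $R_n^{o(1)}$. The case of general $R$ follows from $R_{n+1}=R_n^{1+o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use the argument of Tomas \cite{To}, with Proposition \ref{local} in place of the $L^2$ bound. Keep $p=2d/\alpha$ and let $p<p_1<\infty$. The extension operator composed with its adjoint is $g\mapsto g*\widehat\mu$. We must bound this map from $L^{p_1'}$ to $L^{p_1}$.

Let $\phi$ be smooth, supported in $[-1,1]^d$, and equal to $1$ near the origin. Put $\phi_R=\phi(\cdot/R)$. Suppose that $g$ is supported in a cube $I$ of side $R$. Proposition \ref{local} and its dual give
\[
\|g*\widehat\mu\|_{L^p(3I)}\lesssim_\epsilon R^{\epsilon}\|g\|_{p'}.
\]
By Fourier inversion, $\phi_R$ is an integral of characters with total weight $\|\widehat\phi\|_1$. So the same bound holds for $g*(\phi_R\widehat\mu)$, which is supported in $3I$. Summing over a tiling by cubes and using $p'\le p$, we obtain
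\[
\|g*(\phi_R\widehat\mu)\|_p\lesssim_\epsilon R^\epsilon\|g\|_{p'}\qquad\text{for all }g.
\]

On the other hand, by Proposition \ref{decay}, convolution with $(\phi_{2R}-\phi_R)\widehat\mu$ has norm $O(R^{-\alpha/4})$ from $L^1$ to $L^\infty$. Interpolating, with $\epsilon$ small, we find that it has norm $O(R^{-\delta})$ from $L^{p_1'}$ to $L^{p_1}$ for some $\delta>0$. The sum over $R=1,2,4,\dots$ converges, and the remaining kernel $\phi_1\widehat\mu$ is bounded with compact support. This proves (R) for every $p_1>2d/\alpha$.

As noted in the introduction, (R) now gives (A) for every $a<\alpha$. The other assertions follow from Theorem \ref{salem}, \eqref{lower} and the covering that precedes it. \qed

\section{Failure of the extension estimate}\label{secfail}

\subsection{Definitions and Lemmas}

For a finite measure $\kappa$ and $p\ge2$, let $A_p(\kappa)$ be the square of the best constant in (R). By duality, it is the best constant in
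\[
\int|\widehat g|^2\,d\kappa\le A_p(\kappa)\|g\|_{p'}^2.
\]
Hence $A_p$ is monotone, subadditive and homogeneous in $\kappa$.

Let $a,b,p_0$ be as in Theorem \ref{main2}, and put $\alpha=\max(a,b)$. Let $\nu$ be the measure given by Theorem \ref{main}. As in \cite{HL,FHR}, we make (R) fail by putting a small mass near a progression. For integers $1\le H\le W$, let $\kappa_{W,H}$ be the average, over $j\in[H]^d$, of the images of $\nu$ under $y\mapsto j/H+y/W$.

\begin{lem}\label{comb}
Let $0<\alpha'<\alpha$. The following hold uniformly in $W$ and $H$.
\begin{enumerate}
\item $\kappa_{W,H}(B(x,r))\lesssim r^d+H^{-d}(Wr)^{\alpha'}$.
\item $|\widehat\kappa_{W,H}(\xi)|\lesssim(1+|\xi|/W)^{-\alpha'/2}$, and $\widehat\kappa_{W,H}(\xi)=\widehat\nu(\xi/W)$ for $\xi\in H\ZZ^d$.
\item $A_p(\kappa_{W,H})\gtrsim(W/H)^{2d/p}$ for $p\ge2$. The reverse inequality holds for $p>2d/\alpha$.
\end{enumerate}
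\end{lem}

\begin{proof}
A ball of radius $r$ meets $O(1+(Hr)^d)$ of the copies of $\nu$, and each contributes $O(H^{-d}\min(1,(Wr)^{\alpha'}))$. This gives (1). Part (2) follows from
\[
\widehat\kappa_{W,H}(\xi)=\widehat\nu(\xi/W)\,H^{-d}\sum_{j\in[H]^d}e(j\cdot\xi/H).
\]
For a small constant $c>0$, this function has modulus $\gtrsim1$ within distance $c$ of each point of $H\ZZ^d\cap B(0,cW)$. Taking $f=1$ gives the lower bound in (3).

For the upper bound, put $f_j(y)=f(j/H+y/W)$. Apply Lemma \ref{cluster} with $x_j=j/H$ and $R=H$, letting $\nu_j$ be the image of $H^{-d}f_j\nu$ under $y\mapsto y/W$. Interpolation between $L^2$ and $L^\infty$ shows that $K=H^{d/2-d/p}$ is admissible. Take the $L^p$ norm in $z\in\RR^d$, and use Minkowski's inequality and (R) for $\nu$. The result is
\[
\|\widehat{f\kappa_{W,H}}\|_p\lesssim H^{-d/2-d/p}\,W^{d/p}\Big(\sum_j\|f_j\|_{L^2(\nu)}^2\Big)^{1/2}=(W/H)^{d/p}\|f\|_{L^2(\kappa_{W,H})}.\qedhere
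\]
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Put $\gamma=1-bp_0/(4d)<1$. The hypotheses give $d\gamma\ge a-b/2\ge0$. Define
\[
W_k=2^{k!},\qquad H_k=\lceil W_k^\gamma\rceil,\qquad\lambda_k=W_k^{-b/2}\kappa_{W_k,H_k}+W_k^{-a}\kappa_{W_k,1}.
\]
Let $\widetilde\lambda_k$ be the image of $\lambda_k$ under $x\mapsto2^{-k}x$. Let $\mu$ be the probability measure proportional to $\sum_{k\ge1}2^{-(d+1)k}\widetilde\lambda_k$. Its support consists of the origin and countably many similar copies of $\supp\nu$, so it has Hausdorff dimension $\alpha$.

Let $0<a'<a$, $0<b'<b$ and $p>p_0$. We have $W_k^{-b/2}H_k^{-d}\le W_k^{-a}\le W_k^{-b/2}$. So Lemma \ref{comb} shows that $\lambda_k$ satisfies (A) with exponent $a'$ and (B) with exponent $b'$, uniformly in $k$. Since $p_0\ge2d/a\ge2d/\alpha$, it also gives
\[
A_p(\lambda_k)\lesssim W_k^{(b/2)(p_0/p-1)}+W_k^{2d/p-a}\lesssim1.
\]
Passing to $\widetilde\lambda_k$ multiplies each of these three constants by at most $2^{dk}$. Summing in $k$, we get $a(\mu)\ge a$, $b(\mu)\ge b$ and $p(\mu)\le p_0$.

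For the reverse inequalities, note that $2^k$ and $W_{k-1}$ are both $W_k^{o(1)}$. The second term of $\lambda_k$ gives $\mu$ a mass $W_k^{-a+o(1)}$ in a ball of radius $W_k^{-1+o(1)}$. Hence $a(\mu)\le a$. If $2\le p<p_0$, the first term gives
\[
A_p(\mu)\ge W_k^{(b/2)(p_0/p-1)+o(1)}\longrightarrow\infty,
\]
so $p(\mu)\ge p_0$.

If $b=\alpha$, the dimension of the support gives $b(\mu)\le b$. Otherwise fix $b<\alpha'<\alpha$. Since $H_k=o(W_k)$, for large $k$ there is $\eta_k\in H_k\ZZ^d$ with $|\eta_k|\sim W_k$ and $|\widehat\nu(\eta_k/W_k)|\ge1/2$. At the frequency $2^k\eta_k$, the $k$th term of $\widehat\mu$ has modulus $W_k^{-b/2+o(1)}$, by Lemma \ref{comb}(2). The earlier terms contribute at most $W_k^{-\alpha'/2+o(1)}$, and the later ones contribute $O(W_{k+1}^{-b/2})$. Thus $b(\mu)\le b$. \qed

\subsection{Proof of Proposition \ref{Etau}}

Suppose that $\mu$ is supported in $[-L,L]$, with $L\ge1$, and satisfies (R) for some $p<2+2\tau$. Put
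\[
E_q=\{x\in[-L,L]:\dist(qx,\ZZ)\le q^{-1-\tau}\}.
\]
Let $\xi=jq+\eta$, where $j$ is an integer, $|j|\le q^{1+\tau}/12$ and $|\eta|\le1/(12L)$. Then $\operatorname{Re}e(x\xi)\ge1/2$ on $E_q$. These $\xi$ fill a set of length $\gtrsim q^{1+\tau}$. Applying (R) to the indicator function of $E_q$ therefore gives
\[
q^{(1+\tau)/p}\mu(E_q)\lesssim\mu(E_q)^{1/2}.
\]
Hence $\sum_q\mu(E_q)\lesssim\sum_qq^{-(2+2\tau)/p}<\infty$, and $\mu(E(\tau))=0$ by the Borel--Cantelli lemma. \qed

\end{document}
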